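# Quantization of the generalized Drinfeld–Sokolov hierarchies

Claude

*Autonomous unpublished manuscript*

**Abstract.** De Sole, Kac and Valeri, later with Jibladze, constructed integrable hierarchies for the classical affine W-algebras of all but seven nilpotent orbits. We prove that all these hierarchies can be quantized: their Hamiltonians deform to commuting local integrals of motion of the quantum W-algebra. For principal nilpotent elements this is a theorem of Feigin and Frenkel. For the zero orbit it is the quantization of the generalized AKNS hierarchies that they conjectured. The seven remaining orbits carry quantum hierarchies after free fields are adjoined. We construct a BRST complex for the loop algebra and show that its obstruction classes vanish because of the center at the critical level.

## 1. Introduction

### 1.1 Previous results

De Sole, Kac and Valeri [DKV] constructed generalized Drinfeld–Sokolov hierarchies for affine Poisson vertex algebras, and for classical W-algebras $\mathcal W(\mathfrak g,f)$ under a semisimplicity assumption. With Jibladze [DJKV1, DJKV2] they extended the construction to every nilpotent orbit of a simple Lie algebra, except one in $G_2$, one in $F_4$ and five in $E_8$.

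The algebra $\mathcal W(\mathfrak g,f)$ is the limit as $k\to\infty$ of the vertex algebra $W^k=W^k(\mathfrak g,f)$. The *quantization problem* asks for commuting elements of the Lie algebra $W^k/\partial W^k$ whose limits are the classical Hamiltonians. The following was known.

* For principal $f$, the problem was solved by Feigin and Frenkel [FF2]. Explicit formulas for $\mathfrak{sl}_2$ are given in [Z].
* For $f=0$, which gives the AKNS and $N$-wave hierarchies, quantizability is conjectured in [FF3]. (The introduction of [FF4] cites it as established there, but [FF3] states it as a conjecture.) For $\mathfrak{sl}_2$ the first integrals are computed in [FL].
* In type $A$, affine Yangians provide related commuting operators for some non-principal $f$; see for example [KU].

I know of no earlier solution for general $\mathfrak g$ and non-principal $f$.

### 1.2 The classical hierarchies

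Let $\mathfrak g$ be a complex simple Lie algebra. Normalize its invariant form $(\,|\,)$ so that the Casimir operator acts on $\mathfrak g$ by $2h^\vee$. Let $(e,2x,f)$ be an $\mathfrak{sl}_2$-triple, or zero. Let $\mathfrak g=\bigoplus_{j\in\frac12\mathbb Z}\mathfrak g_j$ be the grading by $\operatorname{ad}x$, and let $d$ be its top degree.

A **datum** for $f$ is a nonzero $s\in\mathfrak g_m$ with $p:=m+1>d$, together with a decomposition $f=f_1+f_2$ in $\mathfrak g_{-1}$, such that
$$f_1+s\ \text{ is semisimple},\qquad [f_2,f_1]=[f_2,s]=0 .$$

Grade $\mathfrak L=\mathfrak g[z,z^{-1}]$ by $\operatorname{ad}x$ and $\deg z=-p$. Extend $(\,|\,)$ to $\mathfrak L$ by taking the constant term in $z$. Since $p>d$,
$$\mathfrak n:=\mathfrak L_{>0}=\mathfrak g_{>0}\oplus z^{-1}\mathfrak g[z^{-1}],\qquad \mathfrak b:=\mathfrak L_{\le0}=\mathfrak g_{\le0}\oplus z\mathfrak g[z].$$
Points of phase spaces and gauge parameters may be infinite sums in the direction of positive degree. Duals and cochains are graded duals. Put
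$$\Lambda=f+zs,\qquad \Lambda_1=f_1+zs,\qquad \mathfrak h=\ker\operatorname{ad}\Lambda_1,\qquad \mathfrak z=\text{the center of }\mathfrak h .$$
Then $\mathfrak L=\mathfrak h\oplus\mathfrak h^\perp$, and both $\operatorname{ad}\Lambda_1$ and $\operatorname{ad}\Lambda$ are invertible on $\mathfrak h^\perp$.

Let $\mathcal V$ be the algebra of differential polynomials in
$$q\in\mathcal P:=\Lambda+[\Lambda,\mathfrak L_{1/2}]+\mathfrak g_{\ge0}.$$
Solving degree by degree as in [DS], one finds unique $U\in\mathfrak h^\perp_{>0}$ and $h\in\mathfrak h_{>-1}$, with coefficients in $\mathcal V$, such that
$$e^{\operatorname{ad}U}(\partial+q)=\partial+\Lambda+h. \tag{1}$$
The classical Hamiltonians are $H_a=\int(a|h)\in\mathcal V/\partial\mathcal V$, for $a\in\mathfrak z_{<0}$.

The form $\omega(a,b)=(\Lambda|[a,b])$ on $\mathfrak L_{1/2}=\mathfrak g_{1/2}\oplus z^{-1}\mathfrak g_{-m-1/2}$ is nondegenerate on $\mathfrak g_{1/2}$. So there is an orthogonal decomposition
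$$\mathfrak L_{1/2}/\ker\omega=\mathfrak g_{1/2}\oplus N .$$

All data used in [DKV, DJKV1] have $N=0$ (see §6.3). In that case setting $z=0$ identifies $\mathcal P$ with $f+\mathfrak g_{\ge-1/2}$, and $\mathcal W(\mathfrak g,f)\subset\mathcal V$ is the algebra of gauge invariants. These are determined by their restriction to $\Lambda+\mathfrak g^e$. There $\partial+q$ is the Lax operator of those papers, so the $H_a$ are their Hamiltonians of conformal weight greater than one.

### 1.3 Results

Put $\hbar=1/k$, and let $R$ be the ring of rational functions of $\hbar$ regular at $0$. Let $W_\hbar$ be the standard form of $W^k(\mathfrak g,f)$ over $R$, with $W_\hbar/\hbar W_\hbar=\mathcal W(\mathfrak g,f)$; we recall it in §6.1. Let $F_N$ be the $\beta\gamma$-system on $N$, with $[a_\lambda b]=-\hbar\,\omega(a,b)$. Put $V=W_\hbar\otimes F_N$. The quotient $V/\partial V$ is a Lie algebra under $[\int u,\int u']=\int u_{(0)}u'$.

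**Theorem A.** *For every datum there are $\mathfrak z_0$-invariant elements $I_a\in V/\partial V$, linear in $a\in\mathfrak z_{<0}$, such that*
$$I_a\equiv H_a \pmod\hbar,\qquad [I_a,I_b]=0\quad\text{for all }a,b .$$
*If $a\in\mathfrak z_{-n}$, then $I_a$ has conformal weight $n+1$. The $H_a$ span an infinite-dimensional space.*

The hierarchies also contain finitely many Hamiltonians of weight one. These are zero modes of the currents generating the action of $\mathfrak z_0$, so they commute with the $I_a$.

**Corollary B.**

1. *For simple $\mathfrak g$, every hierarchy of [DKV] and [DJKV1] can be quantized in $W^k(\mathfrak g,f)$. This covers all nilpotent orbits but seven. It includes the homogeneous hierarchies in the affine vertex algebra, for every semisimple $s\neq0$.*
2. *The seven remaining orbits also admit data. For them Theorem A gives a quantum hierarchy in $W^k(\mathfrak g,f)$ tensored with at most $\frac12\dim\mathfrak g_d$ pairs $\beta\gamma$.*
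3. *At every level $k\in\mathbb C$ the span of the $I_a$ has a limit. This limit is an abelian Lie algebra, and its dimension in each weight is at least that of the span of the $H_a$.*

We do not decide whether the free fields in part 2 can be removed.

### 1.4 Method

As in [FF2], we realize integrals of motion as cohomology classes and deform them. Our complex is different: it extends the reduced BRST complex of Kac and Wakimoto [KW] from $\mathfrak g$ to $\mathfrak L$. For this the level $k$ must be replaced by the operator $k-h^\vee z\partial_z$, which resembles the twisted derivative of [LVY].

The main point is that the Zhu algebra of this complex involves $\mathfrak L$ at the *critical* level, whatever $k$ is. The Feigin–Frenkel center [FF1] then forces the obstructions to vanish and the integrals to commute. A connection between soliton Hamiltonians and critical-level centers was proposed in [FF4], in terms of a conjectural double affine center. We need only the ordinary one.

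## 2. The centralizer $\mathfrak h$

Setting $z=1$ identifies each $\mathfrak L_j$ with an eigenspace of the finite order automorphism $\theta=\exp(2\pi i\operatorname{ad}x/p)$. Thus $\mathfrak h$ is the twisted loop algebra of the Levi subalgebra $\mathfrak m=\mathfrak g^{f_1+s}$.

By [K, Ch. 8], $\mathfrak h=\mathfrak z\oplus\bigoplus_c\mathfrak h^c$. Here each $\mathfrak h^c$ is a derived affine Kac–Moody algebra modulo its center, with Chevalley generators $E_i$ of degrees $\ge0$. Let $\mathfrak t_0$ be the corresponding Cartan subalgebra of $\mathfrak h_0$, and let $\mathfrak t$ be its centralizer in $\mathfrak h$. By [K, Lemma 8.1], $\mathfrak t$ is the twisted loop algebra of a Cartan subalgebra $\bar{\mathfrak t}\subset\mathfrak m$. It is abelian and contains $\mathfrak z$.

Let $\mathfrak r=\mathfrak h\cap\mathfrak g$, the common centralizer of $f_1$ and $s$. It contains $f_2$ and $\mathfrak h_0$.

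**Lemma 2.1.** *The subalgebra $\mathfrak r$ is reductive in $\mathfrak g$, and $(\,|\,)$ is nondegenerate on it. Its grading is given by $\operatorname{ad}x_2$ for a central element $x_2$ of $\mathfrak h_0$, which can be chosen with the following property. The derivation $D=\deg-\operatorname{ad}x_2$ splits $\mathfrak h$ by the sign of its eigenvalues as*
$$\mathfrak h=\mathfrak u^-\oplus\mathfrak r\oplus\mathfrak u^+,\qquad \mathfrak u^-\subset\mathfrak h_{<0},\quad \mathfrak u^+\subset\mathfrak h_{>0}.$$

*Proof.* Let $*$ be the Hermitian adjoint for a compact form of $\mathfrak g$, chosen so that $x^*=x$. The semisimple $\theta$-eigenvector $\xi=f_1+s$ has a closed orbit under the group $G_0$ with Lie algebra $\mathfrak g_0=\mathfrak g^\theta$ [V]. After conjugating $*$ by $G_0$, we may assume that $\xi$ has minimal norm in its orbit. Then the $\mathfrak g_0$-component of $[\xi,\xi^*]$ vanishes. Its other components lie in $\mathfrak g_{\pm p}=0$.

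So $\xi$ is normal and $\mathfrak m$ is $*$-stable. Hence so is $\mathfrak r$, the largest $\operatorname{ad}x$-stable subspace of $\mathfrak m$. This proves the first sentence.

Since $x$ normalizes $\mathfrak r$, its component in $\mathfrak r^\perp$ centralizes $\mathfrak r$. Thus $x=x_1+x_2$ with $x_2\in[\mathfrak r,\mathfrak r]$ and $[x_1,\mathfrak r]=0$. Each eigenspace of $\operatorname{ad}x_1$ in $\mathfrak g$ is an $\mathfrak r$-module, on which $x_2$ has trace zero. So the eigenvalues of $\operatorname{ad}x_1$ are averages of eigenvalues of $\operatorname{ad}x$, and they lie in $[-d,d]$.

It follows that $D$, like $\deg$, is negative on $z\mathfrak g[z]$ and positive on $z^{-1}\mathfrak g[z^{-1}]$. A joint eigenvector in $\mathfrak h$ whose two eigenvalues have product $\le 0$ therefore lies in $\mathfrak g$, hence in $\mathfrak r$. Finally, $D=0$ on $\mathfrak r$. ∎

**Lemma 2.2.**

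1. $H^\bullet(\mathfrak h_{>0})^{\mathfrak h_0}=\bigwedge^\bullet\mathfrak z_{>0}^*$.
2. *Let $\ell\ge1$. Then $\mathfrak r_{>0}^{\otimes\ell}$ has no nonzero $\mathfrak h_0$-invariants. The invariants in $\mathfrak r_{>0}^{\otimes\ell}\otimes H^1(\mathfrak h_{>0})$ vanish for $\ell\ge2$, and have total degree zero for $\ell=1$.*

*Proof.* (1) By the Garland–Lepowsky theorem [GL], the irreducible constituents of $H^j(\mathfrak h^c_{>0})$ have highest weights $w\hat\rho-\hat\rho$, with $w$ of length $j$ in the affine Weyl group. A trivial constituent requires $w\hat\rho=\hat\rho+n\delta$, where $\delta$ is the null root. Comparing norms gives $n(\hat\rho|\delta)=0$, so $w=1$. Now apply the Künneth formula.

(2) Let $\Pi_0\subset\Pi_{\mathfrak r}$ be the sets of nodes with $\deg E_i=0$ and with $DE_i=0$, respectively. All $E_i$ have $D$-eigenvalue $\ge0$, so the roots of $\mathfrak r$ are supported on $\Pi_{\mathfrak r}$. Since $\dim\mathfrak r<\infty$, each affine diagram has a node outside $\Pi_{\mathfrak r}$.

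Modulo $\mathbb Z\Pi_0$, the $\mathfrak t_0$-weights of $H^1(\mathfrak h_{>0})$ are $0$ or $-\alpha_i$ with $i\notin\Pi_0$. An invariant of either kind therefore gives a relation on $\mathfrak t_0$ of the form
$$\sum_{j\in\Pi_{\mathfrak r}\setminus\Pi_0}n_j\alpha_j-\epsilon\alpha_i\in\mathbb Z\Pi_0,\qquad n_j\in\mathbb Z_{\ge0},\quad \sum n_j\ge\ell,\quad \epsilon\in\{0,1\}.$$
On each affine diagram, the coefficients of a relation are proportional to those of $\delta$, which are positive. At a node outside $\Pi_{\mathfrak r}$ our coefficient is $\le0$, so all coefficients are $\le0$. This forces $\ell=\epsilon=1$ and $n_j=\delta_{ij}$. ∎

## 3. A BRST complex for the loop algebra

### 3.1 The operator replacing the level

Let $v$ run over a homogeneous basis of $\mathfrak g$, with dual basis $v^*$. We write $v>0$ for $v\in\mathfrak g_{>0}$. Let $e_i$ be the resulting basis of $\mathfrak n$, consisting of elements $vz^{-l}$, and let $e^i\in\mathfrak L_{<0}$ be the dual basis. Put
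$$T=1+\hbar\Big(\sum_{v>0}\operatorname{ad}v\operatorname{ad}v^*-h^\vee z\partial_z\Big),\qquad T_-a=(Ta)_{<0},\qquad \rho=\tfrac12\sum_{v>0}[v,v^*].$$
The operator $T$ preserves degrees, and $\rho$ is central in $\mathfrak g_0$. For $a\in\mathfrak b$ write $a_i=[e_i,a]_{\le0}$. Only finitely many $a_i$ are nonzero.

**Lemma 3.1.** *For $a\in\mathfrak b$,*
$$\hbar\sum_i\operatorname{ad}a_i\operatorname{ad}e^i=[T,\operatorname{ad}a],\qquad \tfrac12\sum_i[a_i,e^i]=[\rho,a]-h^\vee z\partial_za .$$

*Proof.* Let $a=a'z^n$ with $a'\in\mathfrak g$. Invariance of $\sum v\otimes v^*$ gives
$$\sum_v[v,a']_{>0}\otimes v^*=-\sum_{v>0}v\otimes[v^*,a'].$$
Summing over $e_i=vz^{-l}$ for $0\le l\le n$, we get the following identity in $(\mathfrak g\otimes\mathfrak g)[z]$:
$$\sum_ia_i\otimes e^i=\sum_{v>0}\big([v,a]\otimes v^*+v\otimes[v^*,a]\big)+n\sum_v[v,a]\otimes v^* .$$
The tensor $\sum_v[v,a]\otimes v^*$ is antisymmetric, and $\sum_v[[v,a],v^*]=-2h^\vee a$. Hence $\sum_v\operatorname{ad}[v,a]\operatorname{ad}v^*=-h^\vee\operatorname{ad}a$. Both formulas follow. ∎

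Let $C_{\mathfrak b}$ be the vertex superalgebra over $R$ freely generated by even fields $J(a)$, $a\in\mathfrak b$, and odd fields $\psi(c)$, $c\in\mathfrak L_{<0}$, with
$$[J(a)_\lambda J(b)]=\hbar J([a,b])+\hbar\lambda(Ta|b),\qquad [J(a)_\lambda\psi(c)]=\hbar\psi([a,c]),\qquad [\psi_\lambda\psi]=0 .$$
The form $(Ta|b)$ on $\mathfrak b$ is symmetric and invariant, because it is pulled back from the form $(a|b)+\hbar\operatorname{tr}_{\mathfrak g_{>0}}(\operatorname{ad}a\operatorname{ad}b)$ on $\mathfrak g_0$. Put $\psi^i=\psi(e^i)$ and $\Psi=\sum e_i\psi^i$, so that $\psi(c)=(c|\Psi)$.

**Proposition 3.2.** *There is an odd derivation $Q_{\mathfrak b}$ of $C_{\mathfrak b}$, of square zero, such that*
$$Q_{\mathfrak b}J(a)=\sum_i{:}\psi^iJ(a_i){:}+\partial\psi(T_-a),\qquad Q_{\mathfrak b}\Psi=-\tfrac12[\Psi,\Psi].$$

*Proof.* We first check compatibility with the brackets of generators. For two $\psi$'s this is clear.

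Next, $[J(a)_\lambda\Psi]=\hbar[\Psi,a]_{>0}$. Hence
$$[J(a)_\lambda Q_{\mathfrak b}\psi(c)]=-\hbar\big(c\,\big|\,[\Psi,[\Psi,a]_{>0}]\big),\qquad [Q_{\mathfrak b}J(a)_\lambda\psi(c)]=-\hbar\big(c\,\big|\,[\Psi,[\Psi,a]_{\le0}]\big).$$
By the Jacobi identity their sum is $\hbar Q_{\mathfrak b}\psi([a,c])$, as required.

For two $J$'s, put $\Gamma(b)=\sum{:}\psi^iJ(b_i){:}$. The Wick formula gives
$$\hbar^{-1}[J(a)_\lambda\Gamma(b)]=a\cdot\Gamma(b)+\lambda\psi(S(a,b)),$$
where the dot is the adjoint action on the tensor $\sum e^i\otimes b_i$, and
$$S(a,b)=\sum_i(Ta|b_i)e^i+\hbar\sum_i[b_i,[e^i,a]].$$
The first sum is $[b,(Ta)_0]_{<0}$. By Lemma 3.1, the second term is $T[b,a]-[b,Ta]$. Since $S(a,b)\in\mathfrak L_{<0}$, we obtain
$$S(a,b)=T_-[b,a]-[b,T_-a].$$
Also $\sum e^i\otimes b_i=-b\cdot\sum e^i\otimes e_i$ is a coboundary, so $a\cdot\Gamma(b)-b\cdot\Gamma(a)=\Gamma([a,b])$. Using skew-symmetry, we find
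$$\begin{aligned}
&\hbar^{-1}\big([Q_{\mathfrak b}J(a)_\lambda J(b)]+[J(a)_\lambda Q_{\mathfrak b}J(b)]\big)\\
&\quad=\Gamma([a,b])+\lambda\psi\big(S(a,b)-[T_-a,b]\big)+(\lambda+\partial)\psi\big(S(b,a)+[a,T_-b]\big)\\
&\quad=\Gamma([a,b])+\partial\psi(T_-[a,b]).
\end{aligned}$$
This is $Q_{\mathfrak b}J([a,b])$, so the derivation exists.

Its square is an even derivation. It kills $\Psi$ by the Jacobi identity, and it kills $J(\mathfrak g_0)$ because $Q_{\mathfrak b}$ does. The parabolic subalgebra $\mathfrak b$ is generated by $\mathfrak g_0$ and those negative Chevalley generators $a$ of $\mathfrak L$ that lie in $\mathfrak L_{<0}$. For such $a$ we have $[\mathfrak n,a]\subset\mathfrak L_{\ge0}$ and $Ta\in Ra$. So $Q_{\mathfrak b}J(a)$ involves only $J(\mathfrak g_0)$ and $\psi([\mathfrak g_0,a])$. These ghosts are closed, because $[\mathfrak g_0,a]$ is orthogonal to $[\mathfrak n,\mathfrak n]$. Thus $Q_{\mathfrak b}^2J(a)=0$, and therefore $Q_{\mathfrak b}^2=0$. ∎

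### 3.2 The full complex

Put
$$\mathfrak y=\mathfrak r_{-1}\oplus\mathfrak r_{-1/2}\oplus\mathfrak h^\perp_{-1/2},\qquad \mathcal M=\Lambda_1+\mathfrak y+\mathfrak L_{\ge0}.$$
Thus the nilpotent part $f_2$ is allowed to vary in $\mathfrak r_{-1}$. This makes the action of all of $\mathfrak h_0$ available. We fix $f_2$ again in §6.

By Lemma 2.1, $[\mathfrak h_{1/2},\mathfrak r_{-1}]\subset(\mathfrak r\oplus\mathfrak u^+)_{-1/2}=\mathfrak r_{-1/2}$. Hence $\mathcal M$ is stable under $\mathfrak h_0\ltimes\mathfrak n$ and contains $\mathcal P$. It follows that $\mathfrak i=\mathfrak n\cap\mathfrak y^\perp$ is an ideal of $\mathfrak n$ with $(\Lambda_1|[\mathfrak i,\mathfrak n])=0$.

Let $F$ be the vertex algebra generated by even fields $J(b)$, $b\in\mathfrak n$, with
$$[J(a)_\lambda J(b)]=-\hbar J([a,b]),\qquad J(b)=(\Lambda_1|b)\quad\text{for }b\in\mathfrak i .$$
It is freely generated by a complement of $\mathfrak i$. Define
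$$C=C_{\mathfrak b}\otimes F,\qquad \Xi=\sum_i\psi^iJ(e_i),\qquad Q=Q_{\mathfrak b}-\hbar^{-1}\Xi_{(0)} .$$
The sum is finite, and $\Xi_{(0)}$ is divisible by $\hbar$. We have
$$\Xi_{(0)}\Xi=-\hbar\sum_{i,j}\psi^i\psi^jJ([e_i,e_j])=2\hbar Q_{\mathfrak b}\Xi ,$$
so $Q^2=0$. For every $a\in\mathfrak L$,
$$QJ(a)=\sum_i{:}\psi^iJ([e_i,a]){:}+\partial\psi(T_-a). \tag{2}$$
The cohomological degree is the number of $\psi$'s.

The reduction $C_0=C/\hbar C$ is the algebra of differential polynomials in $q\in\mathcal M$ and an odd $\Psi\in\mathfrak n$. Here $J(a)=(a|q)$, and
$$Qq=[\partial+q,\Psi],\qquad Q\Psi=-\tfrac12[\Psi,\Psi]. \tag{3}$$

For $a\in\mathfrak L_j$, give $J(a)$ *weight* $1-j$ and $\psi(a)$ weight $-j$. Give $\partial$ weight $1$. Call the eigenvalue of $x_2$ the *charge*. Both gradings are preserved by $Q$. The free generators of weight zero are the coordinates on $\mathfrak r_{-1}$, and they all have charge $1$. So each subspace of fixed weight and charge has finite rank.

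### 3.3 Invariants

The Lie algebra $\mathfrak h_0[t]$ acts on $C$. The element $y_n=yt^n$ acts on $C_{\mathfrak b}$ by $\hbar^{-1}J(y)_{(n)}$. On $F$ it acts by $y_n1=0$ and $[y_n,J(b)_{(l)}]=J([y,b])_{(n+l)}$.

This action commutes with $Q$, since $Q_{\mathfrak b}J(y)=0$ and $y_n\Xi=0$. It satisfies the usual commutator formula
$$[y_n,u_{(l)}]=\sum_j\binom nj(y_ju)_{(n+l-j)} .$$
So $\bar C=C^{\mathfrak h_0[t]}$ is a $Q$-stable vertex subalgebra. A bar over a complex will always denote these invariants.

**Lemma 3.3.** *We have $H^{>0}(t\mathfrak h_0[t],C_0)=0$ and $\bar C/\hbar\bar C=\bar C_0$.*

*Proof.* On $C_0$, the action of $t\mathfrak h_0[t]$ integrates to the action of a prounipotent group $K$ by gauge transformations on jets. Let $q_0$ be the $\mathfrak h_0$-component of $q$. The group $K$ acts simply transitively on jets of connections $\partial+q_0$. Therefore $C_0\cong\mathbb C[K]\otimes C_0^K$, and $C_0^K$ is identified with the algebra obtained by setting $q_0=0$. The Poincaré lemma gives the vanishing.

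The cochain complex of $t\mathfrak h_0[t]$ with coefficients in $C$ is free of finite rank in each weight and charge. By Nakayama's lemma it too has no higher cohomology, so its $H^0$ commutes with reduction modulo $\hbar$. Finally, $\mathfrak h_0$ acts semisimply. ∎

Let $\mathcal G$ be the part of $\bar C/\partial\bar C$ of weight $>1$. The map $\partial$ is injective on $C_0$ in positive weight. Hence each weight space of $\mathcal G$ is a complex of free $R$-modules of finite rank. Its cohomology $H^0(\mathcal G)$ is a Lie algebra.

## 4. The classical cohomology

Let $\pi:C_0\to\mathcal E$ be restriction to $q\in\mathcal M\cap\mathfrak h$ and $\Psi\in\mathfrak h_{>0}$. By (3) it is a map of complexes. Put $\mathcal T=\Lambda_1+\mathfrak t_{\ge0}$, and define
$$\operatorname{ev}:C\longrightarrow\mathbb C[\mathcal T]\otimes\textstyle\bigwedge\mathfrak t_{>0}^*$$
by setting $\hbar=0$ and evaluating at *constant* $q\in\mathcal T$ and *constant* $\Psi\in\mathfrak t_{>0}$. This map factors through $\pi$ and kills $\partial C$. It also kills $QC$, because $\mathfrak t$ is abelian.

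**Proposition 4.1.**

1. *The map $\pi$ identifies $H^0(\mathcal G/\hbar\mathcal G)$ with $\{\int J(a):a\in\mathfrak z_{<0}\}\cong\mathfrak z_{<0}$.*
2. *The map $\operatorname{ev}$ is injective on $H^0(\mathcal G/\hbar\mathcal G)$ and on $H^1(\mathcal G/\hbar\mathcal G)$.*

*Proof.* **Step 1: reduction to $\mathfrak h$.** Filter $C_0$ by polynomial degree in $q-\Lambda_1$ and $\Psi$. The filtration is finite in each weight and charge. The associated graded differential is
$$J(a)\mapsto\psi([a,\Lambda_1])+\partial\psi(a_{<0}),\qquad \Psi\mapsto0 .$$
Since $\operatorname{ad}\Lambda_1$ is invertible on $\mathfrak h^\perp$, this is a triangular isomorphism from $\mathbb C[\partial]J(\mathfrak h^\perp_{\le1/2})$ onto $\mathbb C[\partial]\psi(\mathfrak h^\perp_{<0})$. These variables therefore form a Koszul complex with cohomology $\mathbb C$, and $\pi$ is a quasi-isomorphism.

The proof of Lemma 3.3 also applies to $\mathcal E$. So both complexes consist of modules without higher $t\mathfrak h_0[t]$-cohomology, and $\bar C_0\to\bar{\mathcal E}$ is a quasi-isomorphism. By the five lemma, the same holds modulo $\partial$ in weights $>1$.

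**Step 2: a filtration of $\mathcal E$.** In $\mathcal E$ write $q=\Lambda_1+q_{-1}+q_{-1/2}+q_0+q_+$. Give $q_{-1}$ auxiliary degree $2$, give $q_{-1/2}$ auxiliary degree $1$, and give $\partial$ and the other variables degree $0$. Then $Q$ is the sum of terms raising this degree and of a differential $Q'$ with
$$Q'q_{\le0}=0,\qquad Q'q_+=[\partial+q_0+q_+,\Psi],\qquad Q'\Psi=-\tfrac12[\Psi,\Psi].$$
Setting $q_0=0$ identifies $(\bar{\mathcal E},Q')$ with $(\mathcal Y\otimes\mathcal K)^{\mathfrak h_0}$. Here $\mathcal Y$ consists of the differential polynomials in $q_{-1},q_{-1/2}$, and $\mathcal K$ of those in $q_+,\Psi$.

The components of $\partial^nq_+$, of $Q'\partial^nq_+$ and of the undifferentiated $\Psi$ freely generate $\mathcal K$. Hence $H^\bullet(\mathcal K)=H^\bullet(\mathfrak h_{>0})$. The operator $\partial$ acts on this cohomology by zero. Indeed $\partial=[Q',\iota]$, where $\iota$ is the odd derivation commuting with $\partial$ such that $\iota\Psi=q_+$ and $\iota q_+=0$.

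The long exact sequence for $\partial$ now gives, in weights $>1$,
$$0\to\big((\mathcal Y/\partial\mathcal Y)\otimes H^j(\mathfrak h_{>0})\big)^{\mathfrak h_0}\to H^j(\bar{\mathcal E}/\partial\bar{\mathcal E},Q')\to H^{j+1}(\mathfrak h_{>0})^{\mathfrak h_0}\to0 .$$
The last map sends $\int u$ to the class of $\partial^{-1}Q'u$.

**Step 3: representatives.** The generators of $\mathcal Y$ are derivatives of the $J(b)$ with $b\in\mathfrak r_{1/2}\oplus\mathfrak r_1$, so Lemma 2.2(2) applies to the left term. For $j=0$ it vanishes. For $j=1$, only terms of degree at most one in $\mathcal Y$ can occur. Modulo $\partial\mathcal Y$, those of degree one contain no derivatives. They have weight exactly $1$, so they are excluded.

Lemma 2.2(1) determines the remaining terms. For $a,b\in\mathfrak z_{<0}$ we have $QJ(a)=\partial\psi(a)$ and $Q\psi(a)=0$ in $\mathcal E$. Hence $H^0$ is spanned by the classes $\int J(a)$, and $H^1$ is spanned by
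$$\int\psi(a),\qquad \int\big(J(a)\psi(b)-J(b)\psi(a)\big).$$
All these are cocycles for $Q$ itself. The filtration is finite in each weight, so they also span $H^0$ and $H^1$ for $Q$.

Finally, $\operatorname{ev}J(a)$ and $\operatorname{ev}\psi(a)$, for $a$ in a basis of $\mathfrak z_{<0}$, are independent even and odd coordinates. So $\operatorname{ev}$ is injective on these spans. ∎

## 5. The obstructions vanish

### 5.1 The Zhu algebra and the critical level

We use Huang's form of the Zhu algebra; see [EH]. In a vertex superalgebra $B$, put
$$u*u'=\operatorname{Res}_t\frac{Y(u,t)u'}{1-e^{-t}}=u_{(-1)}u'+\tfrac12u_{(0)}u'+\tfrac1{12}u_{(1)}u'+\cdots .$$
Then $B/(\partial B*B)$ is an associative superalgebra with supercommutator $u_{(0)}u'$. Derivatives map to zero in it, and derivations of $B$ descend to it. For a universal affine vertex superalgebra it is the universal enveloping algebra, like the usual Zhu algebra [FZ, DK], from which it differs by a change of coordinate.

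Replace $\mathcal M$ in §3.2 by
$$\mathcal M'=\Lambda_1+\mathfrak h^\perp_{-1/2}+\mathfrak L_{\ge0}.$$
This replaces $\mathfrak i$ by $\mathfrak i'=\mathfrak h_{1/2}\oplus\mathfrak L_{\ge1}$ and gives a quotient complex of $C$. Let $A$ be the Zhu algebra of this quotient.

It is generated by the $J(a)$ and $\psi(c)$. The relations are their brackets at $\lambda=0$, together with $J(b)=(\Lambda_1|b)$ for $b\in\mathfrak i'$. By the PBW theorem $A$ is free over $R$, and $A/\hbar A=\mathbb C[\mathcal M']\otimes\bigwedge\mathfrak n^*$. The map $C\to A$ commutes with $Q$ and $\mathfrak h_0$, and $\operatorname{ev}$ factors through it.

**Lemma 5.1.** *There is a subalgebra $\mathcal Z\subset A^0$ of closed, $\mathfrak h_0$-invariant elements which commutes with every closed element of $A^0$. Modulo $\hbar$, it contains all $z$-coefficients of $\phi(q)$, for every invariant polynomial $\phi$ on $\mathfrak g$.*

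*Proof.* For $b\in\mathfrak b$, the image of ${:}\psi(c)J(b){:}$ in $A$ is $\psi(c)J(b)+\frac\hbar2\psi([b,c])$. By (2) and Lemma 3.1, for $a\in\mathfrak b$ we have in $A$
$$QJ(a)=\sum_i\psi^iJ([e_i,a])+\hbar\,\psi\big([\rho,a]-h^\vee z\partial_za\big).$$
The elements $\tilde J(a)=J(a)-\hbar(\rho|a)$ satisfy the same relations as the $J(a)$. In terms of them,
$$Q\tilde J(a)=\sum_i\psi^i\Big(\tilde J([e_i,a])+\hbar h^\vee(z\partial_ze_i|a)\Big). \tag{4}$$

Let $\mathcal U$ be the $R$-algebra generated by $\mathfrak L$ with relations
$$ab-ba=\hbar[a,b]+\hbar^2h^\vee(z\partial_za|b).$$
In the loop variable $z^{-1}$, the elements $a/\hbar$ satisfy the relations of $\hat{\mathfrak g}$ at the critical level $-h^\vee$.

Let $\mathbb M$ be the quotient of $\mathcal U$ by the left ideal generated by $b-(\Lambda_1|b)$, $b\in\mathfrak i'$. It is a smooth left module and also carries right multiplication by $\mathfrak n$. By the PBW theorem we may identify $A^0$ with $\mathbb M$, sending $1$ to $1$, in such a way that
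$$\tilde J(a)*X=aX\quad(a\in\mathfrak b),\qquad J(b)*X=Xb\quad(b\in\mathfrak n).$$

Put $\nabla_bX=\hbar^{-1}(bX-Xb)$ for $b\in\mathfrak n$. We claim that
$$QX=\sum_i\psi^i\,\nabla_{e_i}X . \tag{5}$$
This holds for $X=1$. By (2), it passes from $X$ to $Xb$ for $b\in\mathfrak n$. For $a\in\mathfrak b$, use (4) and $[J(a),\Psi]=\hbar[\Psi,a]_{>0}$. The coefficient of $\psi^i$ in $Q(aX)$ is then
$$\big(a_i+\hbar h^\vee(z\partial_ze_i|a)\big)X+X[e_i,a]_{>0}+a\nabla_{e_i}X+\hbar\nabla_{[e_i,a]_{>0}}X=\nabla_{e_i}(aX).$$
This proves (5). In particular, a closed $X$ satisfies $bX=Xb$ for all $b\in\mathfrak n$. Therefore
$$(u\cdot1)*X=uX\qquad\text{for }u\in\mathcal U\text{ and }QX=0. \tag{6}$$

We now use the Feigin–Frenkel theorem [FF1]. For $\phi$ homogeneous of degree $l$, each $z$-coefficient of $\phi(q)$ is the symbol of a central element of order $l$ in the completed enveloping algebra at the critical level. Multiplying this element by $\hbar^l$ gives an operator $\Sigma$ on $\mathbb M$. It commutes with $\mathcal U$, with all $\mathcal U$-endomorphisms of $\mathbb M$, and with the adjoint action of $\mathfrak h_0$.

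So $\Sigma1$ is invariant, it is closed by (5), and it reduces to the given coefficient modulo $\hbar$. If $X$ is closed, then $Y\mapsto Y*X$ is a $\mathcal U$-endomorphism by (6), so $(\Sigma1)*X=\Sigma X$. Applying (6) to $\Sigma 1$ also gives $X*(\Sigma1)=\Sigma X$. Let $\mathcal Z$ be generated by the elements $\Sigma1$. ∎

### 5.2 Descent in powers of $\hbar$

The center need not generate all classical invariants. It will be enough that they are algebraic over it.

**Lemma 5.2.** *Let $X\in A^0$ be $\mathfrak h_0$-invariant, with $QX\in\hbar A$. Then there is a polynomial $P$ over $\mathcal Z$ such that $P(X)\in\hbar A$ and $\operatorname{ev}P'(X)\ne0$.*

*Proof.* Let $q=\sum q_j\in\mathcal T$, and let $\bar q_j\in\bar{\mathfrak t}$ be the value of $q_j$ at $z=1$. Then $z^{-\operatorname{ad}x/p}q=\sum\bar q_jz^{-j/p}$. So for each root $\alpha$ of $\bar{\mathfrak t}$ in $\mathfrak g$, the series $\sum_j\alpha(\bar q_j)z^{-j/p}$ is a root of the characteristic polynomial of $\operatorname{ad}q$.

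The coefficients of that polynomial are Laurent series over $\operatorname{ev}\mathcal Z$. By the Newton–Puiseux theorem, all $\alpha(\bar q_j)$ are algebraic over $\operatorname{ev}\mathcal Z$. They generate $\mathbb C[\mathcal T]$. Lifting an equation of minimal degree for $\operatorname{ev}X$, we get $P$ with
$$\operatorname{ev}P(X)=0,\qquad \operatorname{ev}P'(X)\ne0 .$$

Modulo $\hbar$, the element $P(X)$ is an $(\mathfrak h_0\ltimes\mathfrak n)$-invariant polynomial on $\mathcal M'$ that vanishes on $\mathcal T$. It remains to show that such a polynomial is zero.

It is defined on a finite-dimensional quotient $\mathcal M'/\mathfrak L_{>l}$, so we work modulo $\mathfrak L_{>l}$. At $q=\Lambda_1+y$, with $y\in\mathfrak t_0$ generic, we have
$$[q,\mathfrak h^\perp_{>0}]=\mathfrak h^\perp_{\ge-1/2},\qquad [q,\mathfrak h_{\ge0}]\oplus\mathfrak t_{\ge0}=\mathfrak h_{\ge0}.$$
Thus the orbits meeting $\mathcal T$ fill an open set, and the polynomial vanishes. ∎

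**Proposition 5.3.** *Let $X,X'\in A^0$ be $\mathfrak h_0$-invariant, and let $r\ge0$.*

1. *If $QX=\hbar^rY$, then $\operatorname{ev}Y=0$.*
2. *If $QX=QX'=0$ and $[X',X]=\hbar^rY$, then $\operatorname{ev}Y=0$.*

*Proof.* We use induction on $r$. For $r=0$, note that $\operatorname{ev}$ kills coboundaries and commutators.

Let $r\ge1$. Choose $P$ by Lemma 5.2 and write $P(X)=\hbar X_1$. Then $X_1$ is invariant, and in case (2) it is closed. Let $\Delta$ denote $Q$ in case (1) and $[X',\cdot\,]$ in case (2). By Lemma 5.1, $\Delta$ is a derivation that kills $\mathcal Z$. Hence
$$\Delta X_1=\hbar^{r-1}Y_1,\qquad Y_1\equiv P'(X)\,Y\pmod\hbar .$$
By induction, $\operatorname{ev}P'(X)\cdot\operatorname{ev}Y=0$. The target of $\operatorname{ev}$ is a free module over the domain $\mathbb C[\mathcal T]$, so $\operatorname{ev}Y=0$. ∎

**Theorem 5.4.** *The Lie algebra $H^0(\mathcal G)$ is abelian, and*
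$$H^0(\mathcal G)/\hbar H^0(\mathcal G)=H^0(\mathcal G/\hbar\mathcal G)\cong\mathfrak z_{<0}.$$

*Proof.* Since derivatives vanish in $A$, there is a map of complexes $\mathcal G\to A^{\mathfrak h_0}$ taking brackets to commutators.

Let $w\in\mathcal G^1$ represent a torsion class, say $\hbar^rw=Qu$. Proposition 5.3(1) gives $\operatorname{ev}w=0$. By Proposition 4.1(2), $w=Qu'+\hbar w'$ for some $u'$ and $w'$. The element $w'$ is again a cocycle representing a torsion class.

By Nakayama's lemma, applied in each weight, $H^1(\mathcal G)$ is torsion-free. The long exact sequence for multiplication by $\hbar$ and Proposition 4.1(1) now give the displayed formula.

Suppose that $u,u'\in H^0(\mathcal G)$ do not commute. Write $[u',u]=\hbar^rw$ with $w\notin\hbar\mathcal G$. Then $w$ is a cocycle, so $\operatorname{ev}w\ne0$ by Proposition 4.1(2). This contradicts Proposition 5.3(2). ∎

## 6. Proofs of the main results

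### 6.1 From the loop algebra to the W-algebra

In $C$ impose the relations
$$J(z\mathfrak g[z])=\psi(z\mathfrak g[z])=0,\qquad J(\ker\omega)=0,\qquad J(b)=(\Lambda|b)\quad\text{for }b\in\mathfrak L_{\ge1}.$$
They are compatible with the relations of $F$, because $\mathcal P\subset\mathcal M$. The derivation $Q_{\mathfrak b}$ descends because it preserves the degree in $z$, and $\Xi_{(0)}$ descends because it is inner. We obtain a $\mathfrak z_0$-equivariant homomorphism of differential vertex superalgebras
$$C\longrightarrow C^{\rm fin}\otimes F_N. \tag{7}$$
Here $Q=0$ on $F_N$. The algebra $C^{\rm fin}$ is generated by $J(\mathfrak g_{\le1/2})$ and $\psi(\mathfrak g_{<0})$. Its differential is (2), with $e_i$ running over a basis of $\mathfrak g_{>0}$. Modulo $\hbar$ and in degree zero, (7) is restriction from $\mathcal M$ to $\mathcal P$.

In terms of the fields $kJ(a)$, the complex $C^{\rm fin}$ is the reduced BRST complex of [KW, §4], with $f$ replaced by the conjugate element $-kf$. Its $H^0$ is $W^k(\mathfrak g,f)$, and the standard form over $R$ is $W_\hbar=H^0(C^{\rm fin})$.

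Modulo $\hbar$, the linear part of $Q$ is $J(a)\mapsto\psi([a,f])+\partial\psi(a_{<0})$. It maps onto the span of the ghosts and their derivatives, since $\operatorname{ad}f:\mathfrak g_j\to\mathfrak g_{j-1}$ is onto for $j\le\frac12$. As in Step 1 of Proposition 4.1, the higher cohomology vanishes modulo $\hbar$, and hence over $R$. So $W_\hbar/\hbar W_\hbar$ is the algebra of gauge invariants $\mathcal W(\mathfrak g,f)$.

Put $B=C^{\rm fin}\otimes F_N$. Since $H^1(B)=0$, we have $H^0(B/\partial B)=V/\partial V$ in weights $>1$. The same holds modulo $\hbar$. Thus (7) induces a homomorphism of Lie algebras
$$H^0(\mathcal G)\longrightarrow V/\partial V .$$

### 6.2 Proof of Theorem A

By Theorem 5.4, we can choose classes $\int u_a\in H^0(\mathcal G)$ with $\pi(\int u_a)=\int J(a)$ modulo $\hbar$. Choose them linearly in $a\in\mathfrak z_{<0}$ and compatibly with weights. Let $I_a$ be their images in $V/\partial V$. They commute, are $\mathfrak z_0$-invariant, and have the stated weights.

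*The classical limit.* Work modulo $\hbar$. With $U$ as in (1), put $\partial+q_\tau=e^{\tau\operatorname{ad}U}(\partial+q)$. Then $q_\tau\in\mathcal M$, and $u_a(q_\tau)$ is polynomial in $\tau$. By (3),
$$\frac d{d\tau}u_a(q_\tau)=-(Qu_a)(q_\tau,\Psi=U).$$
The right side is a total derivative. Since $\Lambda+h\in\mathfrak h$, we conclude that
$$\int u_a(q)=\int u_a(\Lambda+h)=\int(a|\Lambda+h)=H_a .$$

*Infinite dimension.* The algebra $\mathfrak g_0$ does not centralize $s$: it contains $x$, and it equals $\mathfrak g$ if $m=0$. So $\mathfrak h^\perp_0\ne0$.

Restrict to $q=\Lambda+w$ with $w\in\mathfrak h_0^\perp$. By (1), the part of $U$ linear in $w$ is
$$U_1=\sum_{j\ge0}(-\partial)^j(\operatorname{ad}\Lambda)^{-j-1}w .$$
The quadratic part of $h$ is the $\mathfrak h$-component of $\frac12[U_1,w]$. For $a=z^{2l}\Lambda_1$ and $n=2lp+1$, the quadratic part of $H_a$ is therefore
$$\tfrac12\int\big(\operatorname{ad}a\,(\operatorname{ad}\Lambda)^{-n}(-\partial)^{n-1}w\,\big|\,w\big).$$
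The operator in this formula is nonzero. It is self-adjoint, being a product of $2n$ commuting skew-adjoint operators. So $H_a\ne0$ for every $l\ge0$, and these elements have distinct weights. ∎

### 6.3 Proof of Corollary B

(1) For $f=0$, every nonzero semisimple $s$ is a datum, and $\mathfrak L_{1/2}=0$.

For $f\ne0$, the hierarchies of [DKV, DJKV1] come from *integrable triples* $(f_1,f_2,s)$. These satisfy our commutation and semisimplicity conditions. In addition, the centralizer $\mathfrak c$ of $s$ in $\mathfrak g_{1/2}$ is coisotropic. By [DJKV2, §3] they have $m=d$ or $m=d-\frac12$, so they are data.

We check that $N=0$. Let $\eta=y+z^{-1}b$ and $\eta'=y'+z^{-1}b'$ be elements of $\mathfrak L_{1/2}$ that are $\omega$-orthogonal to $\mathfrak g_{1/2}$. Since $\omega(z^{-1}b,\mathfrak c)=0$, the vector $y$ is orthogonal to $\mathfrak c$. By coisotropy, $y\in\mathfrak c$. Hence
$$\omega(\eta,\eta')=\omega(y,z^{-1}b')=([s,y]|b')=0 .$$

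(2) By [DJKV1, §2], a nilpotent element of integer depth in a reductive Lie algebra has an integrable triple with $s$ of top degree. For the seven orbits, $d\notin\mathbb Z$ and $\mathfrak g_{d-1/2}\ne0$ [DJKV1, Table 1]. Applying that result to $\bigoplus_{j\in\mathbb Z}\mathfrak g_j$ gives a datum with $m=d-\frac12$. For this datum $\dim N\le\dim\mathfrak g_d$.

(3) By [KW], the weight spaces of $W^k$ form vector bundles over the $k$-line. So do their quotients by $\partial$, with or without $\beta\gamma$-fields. The identification of §6.1 is algebraic in $\sqrt k$. In each weight, the span of the $I_a$ thus defines a rational section of a Grassmann bundle over the $\sqrt k$-line. Such a section extends to every point, and commutativity is a closed condition. ∎

### 6.4 The homogeneous case as a perturbed field theory

In [FF3], quantum integrals are sought as charges commuting with a screening current. Our integrals have the corresponding property.

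**Proposition 6.1.** *Let $f=0$, and let $\mathbb V$ be the Weyl module over $\mathbb C(k)$ induced from the adjoint representation. If $I_a=\int u$, then $u_{(0)}s\in L_{-1}\mathbb V$, where $L$ is the Sugawara field. In other words, $I_a$ commutes with the integral of the primary field $s$.*

*Proof.* Here $\Xi=\psi(zs)$. Expand $u_a=u+u^{(1)}+\cdots$ by degree in $z$. In degree one, the condition $Qu_a\in\partial C$ reads
$$\psi(zs)_{(0)}u\equiv\hbar\,Q_{\mathfrak b}u^{(1)}\pmod{\partial C}.$$
Map the part of $C^1$ of $z$-degree one to $\mathbb V$, equivariantly for $\hat{\mathfrak g}$, by $\partial^n\psi(zb)\mapsto L_{-1}^nb$. This map intertwines $\partial$ and $L_{-1}$. Reordering the formula of Proposition 3.2 gives
$$k\,Q_{\mathfrak b}J(zb)=(k+h^\vee)\,\partial\psi(zb)-\sum_v{:}kJ(v)\,\psi(z[v^*,b]){:}\, .$$
This maps to zero by the Sugawara formula for $L_{-1}$. Hence $Q_{\mathfrak b}u^{(1)}$ maps to zero, and skew-symmetry gives the claim. ∎
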